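\documentclass[12pt]{article}
\usepackage[parfill]{parskip}
\usepackage[margin=85pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ro}{\mathring{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}

\title{\bf Einstein Metrics and Volumes of\\ Dehn-Filled Hyperbolic Manifolds to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Filling the cusps of a hyperbolic $n$-manifold along long slopes produces Einstein manifolds that are candidate internal spaces for gravity compactifications. For $n\geqslant4$ their metrics are known through an existence theorem, and a recent Machine Learning study approximated one example with $n=3$. We determine these metrics in every dimension $n\geqslant 3$, to all orders in the inverse slope length. The error bounds hold on the whole manifold and do not depend on the ratios between the slopes. The first correction is an explicit tensor Eisenstein series, and each further correction solves a linear equation on the unfilled manifold. We deduce a complete expansion of the volume, which extends the Neumann--Zagier formula to all dimensions. In particular, long fillings always lower the volume. We also prove that these metrics are strictly stable, that their volumes form a well-ordered set, and that each volume occurs finitely often. The last two statements answer a question of Anderson.
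\end{abstract}

\tableofcontents

\section{Introduction}

The physics of a compactification depends on detailed properties of the internal metric, such as its volume, the sizes of its cycles and the spectrum of its fluctuations. Without supersymmetry or continuous isometries, these are rarely accessible. An important example is the family of Einstein manifolds obtained by Dehn filling the cusps of a hyperbolic $n$-manifold $M$, which enter the proposal of \cite{DST} for de Sitter vacua of M-theory.

These metrics exist by theorems of Thurston \cite{Thurston} for $n=3$, and of Anderson \cite{Anderson} and Bamler \cite{Bamler} in general. In each cusp one chooses a closed geodesic $\sigma_i$, the \emph{slope}, and glues in a Euclidean AdS black hole in which $\sigma_i$ is contractible. If the shortest slope has length $\ell\gg1$, there is an Einstein metric $g_\sigma$ within $O(\ell^{1-n})$ of the glued one. The existence proofs do not identify the correction.

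De Luca \cite{DeLuca} proposed to compute the correction with Neural Networks. He did so for one filling of a three-manifold, reaching an average relative residual of about $10^{-2}$ in the Einstein equation. The higher-dimensional problem was left for future work, and the residual was not related to the distance from the true solution.

For the volume, three dimensions are well understood. Neumann and Zagier \cite{NZ} found its expansion in the slopes, and the volumes are well-ordered by the work of J{\o}rgensen and Thurston \cite{Thurston}. These results use constant curvature, which is lost for $n\geqslant4$. There Anderson \cite{Anderson} showed that $\Vol(g_\sigma)\to\Vol(M)$, and deduced from the Chern--Gauss--Bonnet formula that the volume decreases when $n=4$. He left open whether the set of volumes is well-ordered and whether the volume is finite-to-one. We know of no earlier proof that the volume decreases for $n\geqslant5$.

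In this work we solve the problem analytically for long slopes, in all dimensions. Write $d=n-1$. For every $N$ we construct a metric $g^{(N)}_\sigma$ such that, up to a diffeomorphism,
\begin{equation}\label{eq:intro1}
g_\sigma=g_\sigma^{(N)}+O\big(\ell^{-(N+1)d}\big)
\end{equation}
everywhere and with all derivatives (Theorem \ref{th:metric}). The estimate of \cite{Bamler} is the case $N=0$. The volume also has a complete expansion (Theorem \ref{th:vol}), which begins
\begin{equation}\label{eq:intro2}
\Vol(g_\sigma)=\Vol(M)-\frac1{2d}\Big(\frac{4\pi}{d}\Big)^{d}\sum_i\frac{A_i}{|\sigma_i|^{d}}-\frac18\langle t,St\rangle+O(\ell^{-3d})\,.
\end{equation}
Here $A_i$ is the area of the $i$-th cusp torus and $t=O(\ell^{-d})$ is an elementary function of the slopes. The matrix $S$ is a sum over the horoball packing of $M$. Finally, we compare different fillings accurately enough to answer Anderson's question (Theorem \ref{th:order}). For $n=3$ our volume theorems recover the classical ones, so their new content is in $n\geqslant4$.

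Several tools come from earlier work. We use the Bianchi gauge as in \cite{Biquard,Anderson,Bamler}, and Bamler's observation that the moduli of the cusp tori must be treated separately from other perturbations. The use of Koiso's inequality \cite{Koiso} to control almost Einstein metrics in $L^2$ goes back to unpublished work of Tian and is developed in \cite{FP,HJ,Jaeckel}. Those papers work with negative sectional curvature, which the fillings do not admit for $n\geqslant4$. Our variational identity is a form of the Schl\"afli formula of Rivin and Schlenker \cite{RS}. Eisenstein series give the first correction in the analogous problem of opening the nodes of a hyperbolic surface \cite{OW}.

In Sec.~\ref{sec:formal} we solve the Einstein equation on $M$ as a formal power series. In Sec.~\ref{sec:filled} we turn this series into metrics on the filled manifolds and prove the three theorems. We conclude in Sec.~\ref{sec:concl}. Two technical proofs are given in the appendices.

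\section{Perturbation theory on a cusped manifold}\label{sec:formal}

We first collect the equations and their exact solutions on a cusp. We then extend these solutions to all of $M$, order by order, and evaluate the first order in closed form. No slopes appear in this section.

\subsection{The equations of motion}\label{sub:eom}

Let $(M,g_0)$ be a complete hyperbolic manifold of finite volume and dimension $n=d+1\geqslant3$, with $p\geqslant1$ cusps, all of them toral. On disjoint cusp neighborhoods,
\begin{equation}
g_0=z^{-2}(\dd z^2+\dd x^T\dd x)\,,\qquad z\geqslant1\,,\quad x\in\TT_i=\RR^d/\Lambda_i\,,\qquad A_i\equiv\Vol(\TT_i)\,.
\end{equation}
We set $z=1$ on the rest of $M$. We fix a smooth step function $\chi$, with $\chi(z)=0$ for $z\leqslant1$ and $\chi(z)=1$ for $z\geqslant2$, and call $\chi_i$ its copy in the $i$-th cusp. For a symmetric matrix $v(z)$ we write $[v]\equiv z^{-2}\dd x^Tv\,\dd x$, and $v^\circ$ is the traceless part of $v$. We let $\mathcal V$ be the space of $p$-tuples of traceless symmetric $d\times d$ matrices, with inner product
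\begin{equation}
\langle\tau,\tau'\rangle\equiv\sum_iA_i\tr(\tau_i\tau_i')\,.
\end{equation}

For a tensor field, $k=O(w)$ means that $|\nabla^jk|\leqslant C_jw$ for \emph{every} $j\geqslant0$. We say that $k$ is \emph{rapidly decaying}, and write $k=O(z^{-\infty})$, if $k=O(z^{-q})$ for every $q$. Constants may depend on $M$ and on orders such as $j,q,N$. They never depend on the slopes.

The equation to be solved is
\begin{equation}
\EE(g)\equiv\Ric_g+d\,g=0\,.
\end{equation}
Its linearization at a solution is \cite{Besse}
\begin{equation}\label{eq:lin}
\EE'(h)=\tfrac12Lh-\delta^*\beta h\,,\qquad L\equiv\nabla^*\nabla-2\Ro\,,\qquad\beta\equiv\delta+\tfrac12\dd\tr\,,
\end{equation}
where $\delta=-\Div$ and $(\Ro h)_{ab}=R_{acbe}h^{ce}$. One has $2\beta\delta^*=\nabla^*\nabla+d$, so the Bianchi identity gives $\beta L=(\nabla^*\nabla+d)\beta$.

The operator $L$ preserves the splitting into trace and traceless parts, and acts on the trace as $\nabla^*\nabla+2d$. For traceless $h$ of compact support we have Koiso's inequality \cite{Koiso}, \cite[Sec.~12.H]{Besse}:
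\begin{equation}\label{eq:koiso}
\int|\nabla h|^2\geqslant\int\big(d\,|h|^2+\langle\Ro h,h\rangle\big)\,.
\end{equation}
For $g_0$ we have $\Ro h=h$ on traceless tensors. Hence $L\geqslant d-1>0$ on $L^2(M)$, where $L$ is essentially self-adjoint because $M$ is complete.

Now consider a torus-invariant metric $\dd s^2+\dd x^TG(s)\dd x$. Put $W=\frac12G^{-1}G'$, $a=\sqrt{\det G}$ and $H=\tr W=a'/a$. The mixed components of $\EE$ vanish, and the others are
\begin{equation}\label{eq:ode}
\EE^{\rm tan}=d-W'-HW\,,\qquad\EE_{ss}=d-H'-\tr W^2\,.
\end{equation}
The Einstein equation is therefore equivalent to
\begin{equation}\label{eq:ode2}
a''=d^2a\,,\qquad(aW^\circ)'=0\,,\qquad\tfrac{d-1}{d}\,(a'^2-d^2a^2)=\tr\big[(aW^\circ)^2\big]\,.
\end{equation}
For traceless symmetric matrices $U$ and $\tau$, define
\begin{equation}\label{eq:K}
\begin{gathered}
K(U,\tau)\equiv z^{-2}\dd z^2+\big[e^{U/2}\,\Theta(z^d\tau)\,e^{U/2}\big]\,,\\
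\Theta(\tau)\equiv(1-m^2)^{2/d}\exp\Big(\frac{\operatorname{artanh}m}{m}\,\tau\Big)\,,\qquad m=m(\tau)\equiv\sqrt{\frac{d\,\tr\tau^2}{16(d-1)}}\,.
\end{gathered}
\end{equation}
This metric is defined for $z<z_*\equiv m(\tau)^{-1/d}$. With $s=\log z$ we find
\begin{equation}\label{eq:aW}
a=z^{-d}-m^2z^d\,,\qquad aW^\circ=\tfrac d2\,e^{-U/2}\tau\,e^{U/2}\,,
\end{equation}
and \eqref{eq:ode2} follows because $a'^2-d^2a^2=4d^2m^2$.

These are the AdS--Kasner metrics (see e.g.~\cite{Ren}). The matrix $U$ is the shape of the torus, and $\tau$ is proportional to the holographic stress tensor \cite{dHSS}. The function $\Theta$ involves only even powers of $m$, so it is analytic at the origin, with $\Theta(\tau)=1+\tau+O(|\tau|^2)$. Integrating $a$ in the $i$-th cusp gives
\begin{equation}\label{eq:Kvol}
\Vol_K\{Z\leqslant z<z_*\}=\frac{A_i}{d}\big(Z^{-d}+m^2Z^d-2m\big)\,.
\end{equation}

\subsection{The linear problem}

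The first lemma is the standard argument that an automorphic form approaches its constant term rapidly \cite{MW}. A bar denotes the average over $\TT_i$.

\begin{lemma}\label{lem:avg}
Suppose that $\TT_i$ acts isometrically on a region, preserves $z$, and has generators $\partial_{x_a}=O(z^{-1})$. If $k=O(z^b)$ for some $b$, then $k-\bar k=O(z^{-\infty})$.
\end{lemma}

\begin{proof}
Let $D=\sum_a\mathcal L_{\partial_{x_a}}^2$. Each Lie derivative gains a factor $z^{-1}$, so $D^lk=O(z^{b-2l})$. By Fourier decomposition, $k-\bar k$ is the average of the translates of $D^lk$ against the function $\sum_{\xi\neq0}(-|\xi|^2)^{-l}e^{i\xi\cdot x}$. This function is bounded for $2l>d$, and $l$ can be taken arbitrarily large.
\end{proof}

The linearized equation can now be solved among rapidly decaying tensors, provided the shapes of the tori are allowed to change.

\begin{lemma}\label{lem:lin}
Let $f$ be a rapidly decaying symmetric tensor on $(M,g_0)$ with $\beta f=0$. There are $U\in\mathcal V$ and a rapidly decaying $h$ such that
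\begin{equation}\label{eq:linsolve}
\EE'\Big(h+\sum_i\chi_i[U_i]\Big)=f\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $k=2L^{-1}f\in H^1(M)$. Then $\beta k\in L^2$ and $(\nabla^*\nabla+d)\beta k=2\beta f=0$. Hence $\beta k=0$ and $\EE'(k)=f$.

A unit ball of $\mathbb H^n$ at height $z$ covers its image in $M$ at most $Cz^d$ times. Interior elliptic estimates on such balls give $k=O(z^{d/2})$. By Lemma \ref{lem:avg}, $k-\bar k$ is rapidly decaying in each cusp, and $\EE'(\bar k)=\bar f$ there.

For an invariant vector field $X=\alpha(s)\partial_s+\xi^a(s)\partial_{x_a}$ we have
\[
\mathcal L_Xg_0=2\alpha'\dd s^2+2e^{-2s}\xi_a'\,\dd s\,\dd x^a-2\alpha\,[1]\,.
\]
By integration we can choose $X$ so that $\bar k-\mathcal L_Xg_0=[v]$. This does not change the traceless tangential part of $\bar k$, so $|v^\circ|\leqslant Cz^{d/2}$. Since $\EE'(\mathcal L_Xg_0)=0$, linearizing \eqref{eq:ode} at $W=-1$ gives
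\begin{equation}\label{eq:linode}
(v^\circ)''-d\,(v^\circ)'=-2(\bar f^{\rm tan})^\circ\,,\qquad(d-1)\tr v'=\tr\bar f^{\rm tan}-\bar f_{ss}\,.
\end{equation}
Integrating from infinity, $v=U_i+z^d\tau_i+c\,1+O(z^{-\infty})$, with $U_i$ and $\tau_i$ constant and traceless. The bound on $v^\circ$ forces $\tau_i=0$, and adding a constant to $\alpha$ removes $c$. Call the resulting vector field $X_i$. Then
\[
h=k-\sum_i\big(\mathcal L_{\chi_iX_i}g_0+\chi_i[U_i]\big)
\]
is rapidly decaying and solves \eqref{eq:linsolve}.
\end{proof}

\subsection{The formal solution and its potential}

We regard the stress tensors $\tau\in\mathcal V$ as free parameters. The Einstein equation on $M$ then supplies the shapes.

\begin{proposition}\label{prop:formal}
There are formal power series $U(\tau)=\sum_{j\geqslant1}U^{[j]}(\tau)$ and $h(\tau)=\sum_{j\geqslant1}h^{[j]}(\tau)$ such that
\begin{equation}\label{eq:formal}
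g(\tau)\equiv g_0+\sum_i\chi_i\big(K(U_i(\tau),\tau_i)-g_0\big)+h(\tau)
\end{equation}
solves $\EE=0$ to every order in $\tau$. Here $U^{[j]}$ and $h^{[j]}$ are homogeneous polynomials of degree $j$, with values in $\mathcal V$ and in the rapidly decaying tensors respectively.
\end{proposition}

\begin{proof}
Let $j\geqslant1$. Suppose that the terms of degree less than $j$ have been chosen, so that the truncated ansatz has $\EE=f^{[j]}(\tau)+(\text{degree}>j)$.

For $z\geqslant2$ the ansatz is $K+h$, and $\EE(K)=0$. Hence every term of $f^{[j]}$ contains a coefficient of $h$ or one of its derivatives. The Taylor coefficients of $K$ grow polynomially in $z$, so $f^{[j]}$ is rapidly decaying. The degree $j$ part of the Bianchi identity $\beta_g\EE(g)=0$ reads $\beta_{g_0}f^{[j]}=0$.

Adding $U^{[j]}$ and $h^{[j]}$ changes the degree $j$ part of $\EE$ by $\EE'\big(h^{[j]}+\sum_i\chi_i[U_i^{[j]}]\big)$. We conclude by applying Lemma \ref{lem:lin} to each coefficient of $-f^{[j]}$.
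\end{proof}

Write $m_i=m(\tau_i)$. By \eqref{eq:aW}, the renormalized volume
\begin{equation}\label{eq:Phi}
\Phi(\tau)\equiv\lim_{Z\to\infty}\Big(\Vol_{g(\tau)}\{z\leqslant Z\}+\sum_i\frac{A_i}{d}\big(Z^{-d}+m_i^2Z^d\big)\Big)
\end{equation}
exists coefficient by coefficient. It plays the role of the Neumann--Zagier potential, and it can be computed from $U(\tau)$ alone.

\begin{proposition}\label{prop:schlafli}
We have $\Phi(0)=\Vol(M)$ and, as formal one-forms on $\mathcal V$,
\begin{equation}\label{eq:schlafli}
\dd\Phi=\tfrac14\big\langle\tau,\;e^{-U/2}\,\dd(e^{U})\,e^{-U/2}\big\rangle\,.
\end{equation}
In particular, the linear map $S\equiv U^{[1]}$ is symmetric, and $\Phi=\Vol(M)+\frac18\langle\tau,S\tau\rangle+O(|\tau|^3)$.
\end{proposition}

\begin{proof}
The value at $\tau=0$ is immediate. Let a dot denote a derivative in $\tau$. The scalar curvature is constant, so $\Div(\Div\dot g-\nabla\tr\dot g)+d\tr\dot g=0$. We integrate this over $\{z\leqslant Z\}$. Up to terms that decay rapidly in $Z$,
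\[
\dot\Vol\{z\leqslant Z\}=\frac1{2d}\sum_iA_i\Big(2a\dot H+\frac2dH\dot a+\tr\big(aW^\circ G^{-1}\dot G\big)\Big)\Big|_{z=Z}\,,
\]
where the right side is evaluated on $K(U_i,\tau_i)$.

At each order in $\tau$ the right side is a polynomial in $Z^d$. Since the limit \eqref{eq:Phi} exists, $\dot\Phi$ equals its constant term. The first two summands are $\dot a$ times a power series in $Z^d$, and $\dot a$ is a multiple of $Z^d$, so they do not contribute. By \eqref{eq:aW}, the constant term of the third is
\[
\tfrac d2\tr\big(\tau_i\,e^{-U_i/2}(e^{U_i})^{\textstyle\cdot}\,e^{-U_i/2}\big)\,.
\]
This proves \eqref{eq:schlafli}. Its lowest order is $\frac14\langle\tau,S\,\dd\tau\rangle$, which is closed only if $S$ is symmetric.
\end{proof}

\subsection{The first order in closed form}\label{sub:eis}

For real $\Delta>d$, consider the tensor Eisenstein series
\begin{equation}\label{eq:eis}
\mathcal E(\tau,\Delta)\equiv\sum_i\ \sum_{\gamma\in\Lambda_i\backslash\pi_1M}\gamma^*[z^\Delta\tau_i]\,,
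\end{equation}
where the $i$-th term uses the coordinates of the $i$-th cusp on $\mathbb H^n$. It is dominated by the scalar Eisenstein series, so it converges absolutely.

Place cusp $j$ at infinity. The other lifts of the cusp neighborhoods are horoballs $b$, of Euclidean diameter $D_b$, each covering some cusp $i(b)$. The isometry that takes $b$ to the standard horoball of that cusp is the inversion of radius $\sqrt{D_b}$ about the base of $b$, followed by $x\mapsto O_bx+\text{const}$. This defines $O_b\in\mathrm O(d)$.

\begin{proposition}\label{prop:eis}
The limit $\mathcal E(\tau)\equiv\lim_{\Delta\downarrow d}\mathcal E(\tau,\Delta)$ exists smoothly on compact sets. It can be taken as the linear term of $g(\tau)$, and then
\begin{equation}\label{eq:S}
(S\tau)_j=\frac{\pi^{d/2}\,\Gamma(d/2)}{\Gamma(d)}\;\frac{d-1}{d+1}\;\frac1{A_j}\,\lim_{\Delta\downarrow d}\ \sum_{b\ {\rm mod}\ \Lambda_j}D_b^{\Delta}\;O_b^T\,\tau_{i(b)}\,O_b\,.
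\end{equation}
\end{proposition}

\begin{proof}
The tensor $[z^\Delta\tau_i]$ is transverse and traceless. By \eqref{eq:linode} it is annihilated by $L_\Delta\equiv L+\Delta(\Delta-d)$. The same therefore holds for $\mathcal E(\tau,\Delta)$.

Let $k_\Delta=\sum_i\chi_i[z^\Delta\tau_i]$. Comparison with the scalar series shows that $\mathcal E(\tau,\Delta)-k_\Delta$ is bounded, and hence in $L^2$. Thus
\[
\mathcal E(\tau,\Delta)=k_\Delta-L_\Delta^{-1}(L_\Delta k_\Delta)\,,
\]
where $L_\Delta k_\Delta$ has compact support. This is the usual resolvent formula for continuing Eisenstein series. Since $L\geqslant d-1$, the last term converges in $L^2$ as $\Delta\downarrow d$. As in Lemma \ref{lem:lin}, it converges smoothly on compact sets and its limit is $O(z^{d/2})$. So $\mathcal E(\tau)$ is transverse and traceless, has polynomial growth, and satisfies $\EE'(\mathcal E(\tau))=0$.

We now average $\mathcal E(\tau,\Delta)$ over $\TT_j$. The $\Lambda_j$-orbit of a horoball $b$ unfolds to an integral over $\RR^d$. Center $x$ at the base of $b$, and put $q=|x|^2+z^2$ and $\tilde\tau=O_b^T\tau_{i(b)}O_b$. In the orthonormal frame the integrand is $(D_bz/q)^\Delta\,\mathsf R\,\tilde\tau\,\mathsf R$, where $\mathsf R$ is the reflection of $\RR^n$ along $(x,z)$.

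By $\mathrm O(d)$-equivariance, only the traceless tangential block survives the integration. With $y=|x|^2/q$, the angular average of $\mathsf R\tilde\tau\mathsf R$ is
\[
\Big(1-\frac{4y}{d}+\frac{8y^2}{d(d+2)}\Big)\tilde\tau\,.
\]
The measure $(z/q)^\Delta\dd^dx$ has mass $\pi^{d/2}z^{d-\Delta}\,\Gamma(\Delta-\frac d2)/\Gamma(\Delta)$. With respect to it, $y$ and $y^2$ have means $\frac{d}{2\Delta}$ and $\frac{d(d+2)}{4\Delta(\Delta+1)}$, so the bracket has mean $\frac{\Delta-1}{\Delta+1}$. The average of $\mathcal E(\tau,\Delta)$ is therefore
\[
\Big[z^\Delta\tau_j+z^{d-\Delta}\,\frac{\pi^{d/2}\,\Gamma(\Delta-\frac d2)}{A_j\,\Gamma(\Delta)}\,\frac{\Delta-1}{\Delta+1}\sum_{b\ {\rm mod}\ \Lambda_j}D_b^\Delta\,O_b^T\tau_{i(b)}O_b\Big]\,.
\]
Letting $\Delta\downarrow d$, we see that the limit in \eqref{eq:S} exists and that $\mathcal E(\tau)$ has average $[z^d\tau_j+(S\tau)_j]$. By Lemma \ref{lem:avg},
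\[
h^{[1]}\equiv\mathcal E(\tau)-\sum_j\chi_j\big[z^d\tau_j+(S\tau)_j\big]
\]
is rapidly decaying, as Proposition \ref{prop:formal} requires.
\end{proof}

We make this choice of the linear term from now on.

\section{The filled Einstein metrics}\label{sec:filled}

We recall the existence theorem in Sec.~\ref{sub:filling}, and show in Sec.~\ref{sub:stab} that a small residual implies a small error. The approximate metrics are built in Sec.~\ref{sub:alg}, and the main results are proved in Sec.~\ref{sub:res}.

\subsection{Black holes and Anderson--Dehn filling}\label{sub:filling}

For a non-zero vector $v\in\RR^d$, define
\begin{equation}\label{eq:mut}
\mu(v)\equiv\Big(\frac{4\pi}{d\,|v|}\Big)^{d}\,,\qquad t(v)\equiv\mu(v)\Big(\frac1d-\frac{vv^T}{|v|^2}\Big)\,,\qquad\text{so that}\quad m(t(v))=\frac{\mu(v)}4\,.
\end{equation}
For a primitive $\sigma\in\Lambda_i$, let $B(U,\sigma)\equiv K\big(U,t(e^{U/2}\sigma)\big)$. To recognize this metric, put $\rho=\log(z_*/z)$ and $Q=\mu(e^{U/2}\sigma)^{2/d}e^U$. For any positive matrix $G$, write $G_\sigma\equiv G\sigma\sigma^TG/(\sigma^TG\sigma)$. Then \eqref{eq:K} becomes
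\begin{equation}\label{eq:BH}
B=\dd\rho^2+\dd x^TG_Q(\rho)\,\dd x\,,\qquad G_Q(\rho)=\cosh^{4/d}\!\big(\tfrac{d\rho}2\big)\Big(Q-Q_\sigma+\tanh^2\!\big(\tfrac{d\rho}2\big)Q_\sigma\Big)\,.
\end{equation}
The map $U\mapsto Q$ is a bijection onto the positive matrices with $\sigma^TQ\sigma=(4\pi/d)^2$, which we call \emph{normalized}.

We have $\dd x^TQ_\sigma\dd x=(2/d)^2\dd\theta^2$, where the linear function $\theta$ increases by $2\pi$ along $\sigma$. Hence $B$ closes smoothly at $\rho=0$, on a \emph{core} torus of dimension $n-2$ and volume
\begin{equation}\label{eq:core}
\frac{d}{4\pi}\,A_i\,\mu(e^{U/2}\sigma)\,.
\end{equation}
This is the black hole of \cite{Anderson,Bamler,DeLuca}. We call a region $\{z\geqslant Z\}$, including the core, a \emph{tube}.

We will use two comparison facts, for normalized $Q,Q'$ and small $\eta$. Relative errors are meant in the sense of quadratic forms.
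\begin{itemize}
\item[(B1)] If $Q'=(1+O(\eta))Q$, the two black holes differ by $O(\eta)$ in the coordinates $(\rho,x)$, including at the core. Indeed, the metrics $Q-Q_\sigma$ and $Q'-Q'_\sigma$ on $\RR^d/\RR\sigma$ agree up to a factor $1+O(\eta)$. Moreover $\dd\theta'-\dd\theta$ is a constant one-form of norm $O(\eta)$ on this quotient, and $\tanh^2(d\rho/2)\,\dd\theta$ is smooth at the core.
\item[(B2)] If $G_{Q'}(\rho')=(1+O(\eta))G_Q(\rho)$ with $\rho,\rho'\geqslant1$, then $\rho'-\rho=O(\eta)$ and $Q'=(1+O(\eta))Q$. Indeed, $\log(\sigma^TG_Q\sigma)$ is independent of $Q$ and has $\rho$-derivative at least $2$. One then recovers $Q$ from $G=G_Q(\rho)$ as $\cosh^{-4/d}(\frac{d\rho}2)\big(G+\sinh^{-2}(\frac{d\rho}2)G_\sigma\big)$.
\end{itemize}
In particular, if $U'-U=O(\eta)$, the tubes $\{z\geqslant Z\}$ of $B(U,\sigma)$ and $B(U',\sigma)$ differ by $O(\eta)$. Here we identify them through $(z,x)$ near the boundary and through $(\rho,x)$ further in, absorbing the $O(\eta)$ shift in a unit collar. We use this identification without further comment.

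Now choose a primitive $\sigma_i\in\Lambda_i$ in each cusp, and let $M_\sigma$ be the closed filled manifold. We set
\begin{equation}
\ell\equiv\min_i|\sigma_i|\,,\qquad\eps\equiv\ell^{-d}\,,\qquad g^{(0)}_\sigma\equiv g_0+\sum_i\chi_i\big(B(0,\sigma_i)-g_0\big)\,.
\end{equation}

\begin{theorem*}[Anderson \cite{Anderson}, Bamler \cite{Bamler}]
If $\ell$ is large enough in terms of $M$, then $M_\sigma$ carries a metric $g_\sigma$ with $\EE(g_\sigma)=0$ and
\begin{equation}\label{eq:AB}
g_\sigma=g_\sigma^{(0)}+O(\eps)\,.
\end{equation}
\end{theorem*}

This is \cite[Thm.~1.1]{Bamler}, together with the rate given by its proof. There the glued metric has residual $O(\eps)$, supported in unit collars \cite[Sec.~3]{Bamler}. The correction is the fixed point of a $\frac12$-contraction, in a norm that dominates the uniform H\"older norms, with constants independent of the slopes \cite[Secs.~4 and 5]{Bamler}. Schauder estimates for the gauge-fixed equation control the higher derivatives. By (B1) and (B2), Bamler's glued metric differs from $g^{(0)}_\sigma$ by $O(\eps)$.

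\subsection{Stability and error control}\label{sub:stab}

It is known that $L$ has no kernel for $g_\sigma$ \cite{Anderson,Bamler}. We need a uniform positive lower bound. Koiso's inequality alone does not give one, because of the curvature at the cores, so we combine it with a Hardy inequality.

\begin{proposition}\label{prop:gap}
On $(M_\sigma,g_\sigma)$ we have $L\geqslant\frac2d-\frac{C}{\log\ell}$. In particular, long fillings are strictly stable.
\end{proposition}

\begin{proof}
It suffices to consider traceless $h$. Let $\kappa=\cosh^{-2}(d\rho/2)$ in the tubes $\{z\geqslant2\}$ of $g^{(0)}_\sigma$, and $\kappa=0$ elsewhere. The curvature operator of \eqref{eq:BH} is diagonal \cite[(2.8)]{Anderson}. If $a,b$ are directions along the core, the sectional curvatures are
\[
\sec_{\rho\theta}=-1+\tfrac12(d-1)(d-2)\kappa\,,\quad\sec_{\rho a}=\sec_{\theta a}=-1-\tfrac12(d-2)\kappa\,,\quad\sec_{ab}=-1+\kappa\,.
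\]
The eigenvalues of $\Ro$ on traceless tensors are then $1+c\kappa$, with $c$ among
\[
-\tfrac12(d-1)(d-2)\,,\qquad-1\,,\qquad\tfrac12(d-2)\,,\qquad\tfrac12(d-2)(d+1)\,.
\]
The last value belongs to $\mathrm{diag}(1,1,-\frac2{d-1},\dots,-\frac2{d-1})$. By \eqref{eq:AB}, the metric $g_\sigma$ therefore satisfies
\begin{equation}\label{eq:Rbound}
\langle\Ro h,h\rangle\leqslant\big(1+\tfrac12(d-2)(d+1)\kappa+C\eps\big)|h|^2\,.
\end{equation}

For any vector field $Y$, expanding $\int\big|\nabla|h|+|h|Y\big|^2\geqslant0$ and using Kato's inequality gives $\int|\nabla h|^2\geqslant\int(\Div Y-|Y|^2)|h|^2$. In the black hole, the smooth field $Y_0=d\tanh(d\rho/2)\,\partial_\rho$ has $\Div Y_0=d^2$ and $|Y_0|^2=d^2(1-\kappa)$.

Take $Y=\zeta Y_0$, where $\zeta$ rises from $0$ at $z=2$ to $1$ at $z=\sqrt\ell$, with $|\nabla\zeta|\leqslant C/\log\ell$. Where $\zeta\neq1$ we have $\kappa\leqslant C\ell^{-d/2}$. Passing from $g^{(0)}_\sigma$ to $g_\sigma$ costs $O(\eps)$, so
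\begin{equation}\label{eq:hardy}
\int|\nabla h|^2\geqslant\int\Big(d^2\kappa-\frac C{\log\ell}\Big)|h|^2\,.
\end{equation}
We add \eqref{eq:koiso} with weight $\frac2d$ to \eqref{eq:hardy} with weight $1-\frac2d$, subtract $2\int\langle\Ro h,h\rangle$, and use \eqref{eq:Rbound}. The result is
\[
\int\langle Lh,h\rangle\geqslant\int\Big(\frac2d+\frac{d-2}{d}\,\kappa-\frac C{\log\ell}\Big)|h|^2\,.\qedhere
\]
\end{proof}

We normalize the Einstein--Hilbert action so that it equals the volume on solutions:
\begin{equation}\label{eq:action}
\mathcal I(g)\equiv-\frac1{2d}\int\big(R_g+d(d-1)\big)\dd v_g=\int\Big(1-\frac{\tr_g\EE(g)}{2d}\Big)\dd v_g\,.
\end{equation}

\begin{proposition}\label{prop:post}
There are $\delta_0,C>0$ such that the following holds for large $\ell$. If $g$ is a smooth metric on $M_\sigma$ with $\|g-g_\sigma\|_{C^5}\leqslant\delta_0$, there is a diffeomorphism $\varphi$ with
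\begin{equation}\label{eq:post}
\|\varphi^*g-g_\sigma\|_{H^1}\leqslant C\,\|\EE(g)\|_{L^2}\,,\qquad|\mathcal I(g)-\Vol(g_\sigma)|\leqslant C\,\|\EE(g)\|_{L^2}^2\,.
\end{equation}
If moreover $g-g_\sigma=O(\eta)$ with $\eta$ small, then $\varphi^*g-g_\sigma=O(\eta)$.
\end{proposition}

The proof is in App.~\ref{app:post}. The statement applies to any smooth trial metric in this neighborhood, however it was obtained. It shows that a mean square loss controls the true error there, and that $g_\sigma$ is the only solution in the neighborhood up to isometry.

An integral estimate says little deep in a tube, where the volume is very small. This matters when one slope is much longer than another. The next lemma, a quantitative version of Birkhoff's theorem, covers that region. It is proved in App.~\ref{app:tube}.

\begin{lemma}\label{lem:tube}
Let $g$ solve $\EE(g)=0$ on the tube $\{z\geqslant Z\}$ of $B_0=B(U_0,\sigma_i)$, where $|U_0|\leqslant1$, $Z$ is large and $Z\leqslant|\sigma_i|^{2/3}$. Let $Z^{-q_0}\leqslant\eta\leqslant\delta$, with $q_0$ fixed and $\delta$ small. Suppose that $g-B_0=O(\delta)$ on the tube, and that $g-B_0=O(\eta)$ for $Z\leqslant z\leqslant8Z$.

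Then there are $U=U_0+O(\eta)$ and a diffeomorphism $\psi$ from the tube of $B(U,\sigma_i)$ to the tube of $B_0$, equal to the identity near $z=Z$, such that $\psi^*g-B(U,\sigma_i)$ is $O(\eta)$ everywhere and is $O(z^{-\infty})$ for $z\geqslant4Z$.
\end{lemma}

\subsection{The algorithm}\label{sub:alg}

Fix an order $N\geqslant0$. A superscript $\leqslant N$ denotes truncation at degree $N$.

\begin{enumerate}
\item[] \textbf{Step 1.} Compute $U^{\leqslant N}$ and $h^{\leqslant N}$ from Propositions \ref{prop:formal} and \ref{prop:eis}. This is a finite set of linear problems on $M$, and it is solved once for all fillings.

\item[] \textbf{Step 2.} Given the slopes, solve the finite-dimensional \emph{filling equations}
\begin{equation}\label{eq:match}
\tau_i=t\big(e^{U_i/2}\sigma_i\big)\,,\qquad U=U^{\leqslant N}(\tau)\,.
\end{equation}
As a function of $\tau$ in the unit ball, the right side has size and Lipschitz constant $O(\eps)$. For large $\ell$, iteration therefore converges to a unique solution in this ball. It satisfies $\tau=t+O(\eps^2)$, where $t\equiv(t(\sigma_i))_i$.

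\item[] \textbf{Step 3.} With these values of $\tau$ and $U$, set
\begin{equation}\label{eq:gN}
g_\sigma^{(N)}\equiv g_0+\sum_i\chi_i\big(B(U_i,\sigma_i)-g_0\big)+\big(1-\chi(z/\sqrt\ell)\big)\,h^{\leqslant N}(\tau)\,.
\end{equation}
\end{enumerate}
This is a smooth metric on $M_\sigma$. For $N=0$ it is the metric $g^{(0)}_\sigma$ defined above.

\begin{lemma}\label{lem:res}
We have $\EE(g^{(N)}_\sigma)=O(\eps^{N+1})$. For $N'\geqslant N$ we have $g^{(N')}_\sigma-g^{(N)}_\sigma=O(\eps^{N+1})$.
\end{lemma}

\begin{proof}
The residual vanishes for $z\geqslant2\sqrt\ell$. For $z\leqslant2\sqrt\ell$, equation \eqref{eq:match} gives $B(U_i,\sigma_i)=K(U_i,\tau_i)$. Since $h^{\leqslant N}$ decays rapidly, removing the cutoff there changes the metric by less than any power of $\eps$. So we may replace \eqref{eq:gN} by the ansatz \eqref{eq:formal} with $U$ and $h$ truncated. Its residual has no Taylor terms of degree at most $N$.

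In this region $z^d|\tau|\leqslant C\ell^{-d/2}$. Along the segment from $0$ to $\tau$, the $j$-th $\tau$-derivatives of $K$ are therefore $O(z^{jd})$. For $z\geqslant2$, every term of $\EE(K+h)-\EE(K)$ carries a rapidly decaying factor from $h$. The $\tau$-derivatives of the residual are thus bounded uniformly, and Taylor's theorem gives the first claim.

The contractions in Step 2 for $N$ and $N'$ differ by $O(\eps^{N+2})$ on $|\tau|\leqslant C\eps$. So the two values of $\tau$ differ by $O(\eps^{N+2})$, and those of $U$ and $h$ by $O(\eps^{N+1})$. The second claim follows directly for $z\leqslant2\sqrt\ell$, and from (B1) in the remaining tubes.
\end{proof}

\subsection{Results}\label{sub:res}

\subsubsection{The metric}

\begin{theorem}\label{th:metric}
Let $n\geqslant3$ and $N\geqslant0$. If $\ell$ is large enough in terms of $M$ and $N$, there is a diffeomorphism $\varphi$ of $M_\sigma$ such that, for every $k$,
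\begin{equation}
\big\|\varphi^*g_\sigma-g_\sigma^{(N)}\big\|_{C^k(M_\sigma)}\leqslant C(M,N,k)\;\ell^{-(N+1)d}\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $N'=2N+2$. By \eqref{eq:AB} and Lemma \ref{lem:res}, $g^{(N')}_\sigma-g_\sigma=O(\eps)$. The volume is bounded, so the residual of $g^{(N')}_\sigma$ has $L^2$ norm $O(\eps^{N'+1})$. By Proposition \ref{prop:post} there is a metric $g$ isometric to $g_\sigma$ with
\[
g-g^{(N')}_\sigma=O(\eps)\,,\qquad\|g-g_\sigma^{(N')}\|_{L^2}\leqslant C\eps^{N'+1}\,.
\]
Put $Z=2\sqrt\ell$. For $z\leqslant8Z$, we lift balls of a fixed radius to the universal cover, as in Lemma \ref{lem:lin}. On these lifts the $L^2$ norm of the difference is at most $CZ^{d/2}\eps^{N'+1}\leqslant C\eps^{2N+2}$.

All derivatives of the difference are bounded. By interpolation, each of them is at most a constant times the square root of this norm. Hence $g-g_\sigma^{(N')}=O(\eps^{N+1})$ for $z\leqslant8Z$.

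For $z\geqslant Z$, the metric $g^{(N')}_\sigma$ is a black hole. We apply Lemma \ref{lem:tube} in each tube, with $\delta=\eps$ and $\eta=\eps^{N+1}$, and then (B1). After a diffeomorphism supported in the tubes, the estimate holds on all of $M_\sigma$. Finally, Lemma \ref{lem:res} allows us to replace $N'$ by $N$.
\end{proof}

For $N=1$, the theorem says that on every fixed compact subset of $M$
\begin{equation}\label{eq:first}
\varphi^*g_\sigma=g_0+\lim_{\Delta\downarrow d}\ \sum_i\sum_{\gamma\in\Lambda_i\backslash\pi_1M}\gamma^*\big[z^\Delta\,t(\sigma_i)\big]+O(\ell^{-2d})\,.
\end{equation}
Since the estimate is uniform, it also controls the small cycles. At order $N$, the image under $\varphi$ of the $i$-th core torus has volume \eqref{eq:core}, with $U=U_i$, up to a \emph{relative} error $O(\eps^{N+1})$.

\subsubsection{The volume}

\begin{theorem}\label{th:vol}
Let $\tau$ and $U$ solve the filling equations \eqref{eq:match} at order $N$. For large $\ell$,
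\begin{equation}\label{eq:volN}
\Vol(g_\sigma)=\Phi^{\leqslant N}(\tau)-\frac1{2d}\sum_iA_i\,\mu\big(e^{U_i/2}\sigma_i\big)+O(\eps^{N+1})\,.
\end{equation}
In particular, with $S$ given by \eqref{eq:S},
\begin{equation}\label{eq:vol2}
\Vol(g_\sigma)=\Vol(M)-\frac1{2d}\sum_iA_i\,\mu(\sigma_i)-\frac18\langle t,St\rangle+O(\eps^3)\,,
\end{equation}
and $\Vol(g_\sigma)<\Vol(M)$.
\end{theorem}

\begin{proof}
By Theorem \ref{th:metric}, it suffices to compute $\Vol(g^{(N)}_\sigma)$. We split $M_\sigma$ at $z=2$ and use \eqref{eq:Kvol}:
\[
\Vol(g_\sigma^{(N)})+\frac2d\sum_iA_im_i=\Vol\{z\leqslant2\}+\sum_i\frac{A_i}d\big(2^{-d}+2^dm_i^2\big)+\int_{2\leqslant z\leqslant2\sqrt\ell}\big(\dd v_{g^{(N)}_\sigma}-\dd v_K\big)\,.
\]
We expand the right side in $\tau$ as in Lemma \ref{lem:res}. The Taylor coefficients of the last integrand decay rapidly, so we may remove the cutoff and extend their integrals to infinity. By \eqref{eq:Phi}, the result is $\Phi^{\leqslant N}(\tau)+O(\eps^{N+1})$. Since $m_i=\frac14\mu(e^{U_i/2}\sigma_i)$, this proves \eqref{eq:volN}.

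For $N=2$ we have $\tau=t+O(\eps^2)$ and $U=St+O(\eps^2)$. From \eqref{eq:mut},
\[
\mu(e^{U_i/2}\sigma_i)=\mu(\sigma_i)+\tfrac d2\tr\big(t(\sigma_i)U_i\big)+O(\eps^3)\,.
\]
At second order, the sum in \eqref{eq:volN} thus contributes $-\frac14\langle t,St\rangle$. By Proposition \ref{prop:schlafli}, $\Phi$ contributes $\frac18\langle t,St\rangle$. This gives \eqref{eq:vol2}. The first-order loss is at least $c\,\eps$ for some $c>0$, so it dominates the remaining terms.
\end{proof}

Table \ref{tab:c} lists the leading coefficient. It can be checked independently in two dimensions. For $n=3$ it is the Neumann--Zagier value $\pi^2$ \cite{NZ}. For $n=4$, the Chern--Gauss--Bonnet formula gives the loss as $\frac16\int|\mathrm{Weyl}|^2$ \cite[(1.7)]{Anderson}. The black hole has $|\mathrm{Weyl}|^2=3\kappa^2$, whose integral is $A_i\mu(\sigma_i)$, in agreement with \eqref{eq:vol2}.

\begin{table}[ht]
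\centering
\begin{tabular}{c|ccccc}
\toprule
$n$&3&4&5&6&7\\
\midrule
$c_n$&$\pi^2$&$32\pi^3/81$&$\pi^4/8$&$512\pi^5/15625$&$16\pi^6/2187$\\
\bottomrule
\end{tabular}
\caption{\small The leading loss of volume is $c_n\sum_iA_i/|\sigma_i|^{n-1}$, with $c_n=\frac1{2d}(4\pi/d)^d$.}\label{tab:c}
\end{table}

Our constants do not depend on the longest slope, so cusps may also be left open. Let some of the $|\sigma_i|$ tend to infinity while the other slopes stay fixed. By \eqref{eq:AB}, a subsequence of the $g_\sigma$ converges smoothly on compact sets to a complete Einstein metric on the partial filling, as in \cite{Anderson}. The volumes converge too, because $\Vol\{z\geqslant Z\}\leqslant CZ^{-d}$. Theorems \ref{th:metric} and \ref{th:vol} pass to this limit, with $\mu(\infty)=0$ and $t(\infty)=0$. This covers the family studied in \cite{DeLuca}, where one cusp is filled with $A=8$ and $|\sigma|^2=16k^2+4$, for large $k$.

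\subsubsection{The set of volumes}

The error in Theorem \ref{th:vol} is governed by the shortest slope, so it can hide the effect of a much longer one. The error in the next formula is small compared with the contribution of the slopes that change.

\begin{proposition}\label{prop:swap}
Let $\sigma$ and $\sigma'$ agree outside a non-empty set $I$ of cusps, and let all their slopes have length at least $\ell$, with $\ell$ large. Put $\lambda=\min_{i\in I}\min(|\sigma_i|,|\sigma_i'|)$. Then
\begin{equation}\label{eq:swap}
\Vol(g_{\sigma'})-\Vol(g_\sigma)=\frac1{2d}\sum_{i\in I}A_i\big(\mu(\sigma_i)-\mu(\sigma_i')\big)+O\big(\ell^{-d/2}\lambda^{-d}\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $Z=\sqrt\lambda$. For each $i\in I$ we apply Lemma \ref{lem:tube} to $g_{\sigma'}$, with $U_0=0$ and $\delta=\eta=\eps$. After a diffeomorphism, $g_{\sigma'}=K(U_i,\tau_i')+O(z^{-\infty})$ for $z\geqslant4Z$. Here $U_i=O(\eps)$ and $\tau_i'=t(e^{U_i/2}\sigma_i')$. Put $\tau_i=t(e^{U_i/2}\sigma_i)$.

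We define a metric $g$ on $M_\sigma$ by modifying $g_{\sigma'}$ in these tubes:
\begin{itemize}
\item on $[4Z,8Z]$ we interpolate from $g_{\sigma'}$ to $K(U_i,\tau_i')$;
\item on $[8Z,16Z]$ we use \eqref{eq:K} with $\tau$ replaced by $\tau_i'+\chi(z/8Z)(\tau_i-\tau_i')$;
\item for $z\geqslant16Z$ we use $K(U_i,\tau_i)=B(U_i,\sigma_i)$.
\end{itemize}
Both $Z^d|\tau_i|$ and $Z^d|\tau_i'|$ are $O(\lambda^{-d/2})$. By \eqref{eq:AB} and (B1), it follows that $g-g_\sigma=O(\ell^{-d/2})$. The residual of $g$ is $O(\lambda^{-d/2})$, and its support has volume $O(Z^{-d})=O(\lambda^{-d/2})$. Proposition \ref{prop:post} therefore gives
\[
\Vol(g_\sigma)=\mathcal I(g)+O(\lambda^{-3d/2})\,.
\]

We compare $\mathcal I(g)$ with $\mathcal I(g_{\sigma'})=\Vol(g_{\sigma'})$ region by region. On $[4Z,8Z]$ they differ by less than any power of $\lambda^{-1}$. For $z\geqslant8Z$ we can replace $g_{\sigma'}$ by $K(U_i,\tau_i')$ with the same accuracy.

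On $[8Z,16Z]$, both metrics equal the hyperbolic metric $K(U_i,0)$, plus an invariant traceless tangential tensor of size $O(\lambda^{-d/2})$, plus $O(\lambda^{-d})$. Such a tensor changes neither the volume form nor the scalar curvature at first order. So the two actions on this region differ by $O(\lambda^{-d}Z^{-d})=O(\lambda^{-3d/2})$.

For $z\geqslant16Z$ we use \eqref{eq:Kvol}, where the terms $m^2(16Z)^d$ are $O(\lambda^{-3d/2})$. Altogether,
\[
\Vol(g_{\sigma'})-\Vol(g_\sigma)=\frac2d\sum_{i\in I}A_i\big(m(\tau_i)-m(\tau_i')\big)+O(\lambda^{-3d/2})\,.
\]
Finally $4m(\tau_i)=\mu(\sigma_i)+O(\eps\lambda^{-d})$, and likewise for $\tau_i'$. Since $\lambda\geqslant\ell$, this proves \eqref{eq:swap}.
\end{proof}

Let $\mathcal P_M$ be the set of tuples $\sigma$ whose entries are either $\infty$ or primitive vectors, up to sign, of length at least $\ell_M$. It is a compact space, being a product of one-point compactifications of discrete sets. By \eqref{eq:swap}, $\Vol(g_\sigma)$ extends to a continuous function $\nu$ on $\mathcal P_M$. Its new values are the volumes of the partial fillings, and $\nu(\infty,\dots,\infty)=\Vol(M)$. Equation \eqref{eq:swap} remains valid for $\nu$ by continuity.

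\begin{theorem}\label{th:order}
For each $M$ one can choose $\ell_M$ so that the following statements hold.
\begin{enumerate}
\item[(a)] Suppose that $\sigma'$ is obtained from $\sigma\in\mathcal P_M$ by replacing one or more finite slopes with slopes at least twice as long, or with $\infty$. Then $\nu(\sigma)<\nu(\sigma')$.
\item[(b)] The function $\nu$ is finite-to-one. Its image is well-ordered, of order type $\omega^p+1$.
\item[(c)] Fix $n\geqslant4$, and let $M$ range over all cusped hyperbolic $n$-manifolds of finite volume with toral cusps. The union of the sets $\nu(\mathcal P_M)$ is closed and well-ordered, of order type $\omega^\omega$. Each value is taken by finitely many pairs $(M,\sigma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Each changed slope has $\mu(\sigma_i')\leqslant2^{-d}\mu(\sigma_i)$. The main term of \eqref{eq:swap} is therefore at least $c\lambda^{-d}$, with $c=c(M)>0$. It exceeds the error when $\ell_M$ is large.

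(b) Take any sequence of distinct elements of $\mathcal P_M$. It has a subsequence in which each entry is either constant, or finite and at least doubling in length at every step. By (a), $\nu$ increases strictly along this subsequence. So there is no infinite fiber and no infinite decreasing sequence of values.

The function $\nu$ is continuous and finite-to-one on a compact space. The $j$-th derived set of its image is therefore the image of the $j$-th derived set of $\mathcal P_M$, which consists of the tuples with at least $j$ infinite entries. For $j=p$ we obtain the single point $\Vol(M)$, and by (a) this is the maximum of the image. The order type is thus $\omega^p+1$.

(c) We enlarge $\ell_M$ so that $\nu\geqslant\Vol(M)-1$. For $n\geqslant4$, there are finitely many hyperbolic $n$-manifolds below any given volume \cite{Wang}. Every bounded part of the union therefore lies in finitely many of the compact sets in (b), and has order type less than $\omega^\omega$. Finite covers provide manifolds with arbitrarily many toral cusps, so the union contains subsets of type $\omega^p$ for all $p$.
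\end{proof}

\section{Conclusions and outlook}\label{sec:concl}

We have reduced the construction of long Einstein fillings, to any order and in any dimension, to linear problems on the unfilled manifold and the finite-dimensional equations \eqref{eq:match}. The first correction to the metric and the first two corrections to the volume are explicit in terms of the slopes and the horoball packing. The same analysis gives strict stability, and extends the J{\o}rgensen--Thurston description of the set of volumes to these Einstein metrics.

The results are asymptotic in $\ell$. The constants depend on $M$ and we have not evaluated them, so we do not certify an error for a particular short filling, such as the case $k=5$ of \cite{DeLuca}. Numerical methods remain useful in that regime. There, $g^{(1)}_\sigma$ is a natural starting point for training, and \eqref{eq:vol2} is a gauge-independent benchmark as the slopes grow.

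We do not claim that the series converge. Finding their large-order behavior for $n\geqslant4$ is an open problem. Another is to include the warping, flux and Casimir energy of \cite{DST}, which would require a replacement for the exact cusp solutions \eqref{eq:K}.

\appendix

\section{Additional details on the error bound}\label{app:post}

\begin{proof}[Proof of Proposition \ref{prop:post}]
By \eqref{eq:AB}, the curvature of $g_\sigma$ and all its derivatives are bounded uniformly. As in \cite[Sec.~4]{Bamler}, we define H\"older norms by pulling back with the exponential map to balls of a fixed radius. Schauder estimates then hold with uniform constants.

We first fix the gauge. For a vector field $X$, let $\varphi_X(y)=\exp_yX(y)$, and consider the map
\[
X\longmapsto\beta_{g_\sigma}(\varphi_X^*g)\,,\qquad C^{3,\alpha}\to C^{1,\alpha}\,.
\]
At $g=g_\sigma$ and $X=0$ it vanishes, and its derivative is $2\beta\delta^*=\nabla^*\nabla+d$. By the maximum principle and Schauder estimates, this operator has a uniformly bounded inverse. The derivative changes by a uniformly small amount when $\|X\|_{C^{3,\alpha}}$ and $\|g-g_\sigma\|_{C^5}$ are small.

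The inverse function theorem thus gives a zero with $\|X\|_{C^{3,\alpha}}\leqslant C\|g-g_\sigma\|_{C^5}$. The map $\varphi=\varphi_X$ is a local diffeomorphism of a closed manifold and is homotopic to the identity, so it is a diffeomorphism. Elliptic regularity shows that $X$ is smooth, and that $X=O(\eta)$ if $g-g_\sigma=O(\eta)$. This proves the last assertion of the proposition.

Now $h=\varphi^*g-g_\sigma$ satisfies $\beta h=0$ and $\|h\|_{C^2}\leqslant C\delta_0$. By \eqref{eq:lin},
\[
\varphi^*\EE(g)=\tfrac12Lh+\mathcal N\,,\qquad|\mathcal N|\leqslant C\big(|h||\nabla^2h|+|\nabla h|^2+|h|^2\big)\,.
\]
Proposition \ref{prop:gap} and the curvature bound give $\int\langle Lh,h\rangle\geqslant c\|h\|_{H^1}^2$. We also have $\int|\mathcal N||h|\leqslant C\delta_0\|h\|^2_{H^1}$. For small $\delta_0$, pairing the equation with $h$ gives the first bound in \eqref{eq:post}.

The metric $g_\sigma$ is a critical point of $\mathcal I$. After one integration by parts, the second derivative of $u\mapsto\mathcal I(g_\sigma+uh)$ is bounded by $C\|h\|^2_{H^1}$ on $[0,1]$. The second bound follows from the first, because $\mathcal I(\varphi^*g)=\mathcal I(g)$.
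\end{proof}

\section{Additional details on the tubes}\label{app:tube}

\begin{proof}[Proof of Lemma \ref{lem:tube}]
We write $\sigma=\sigma_i$, and let $q>0$ be arbitrary.

\textbf{Step 1} (averaging). In the metric $B_0$, each $\partial_{x_a}$ is a combination of $\partial_\theta$ and of unit translations along the core, with coefficients $O(1/|\sigma|)$. These Killing fields are $O(e^\rho)$, and $z_*$ is comparable to $|\sigma|$. Hence $\partial_{x_a}=O(z^{-1})$, including at the core.

We apply Lemma \ref{lem:avg} to $g-B_0$. The average $\bar g$ is a smooth invariant metric with
\[
g-\bar g=O(z^{-q})\,,\qquad\EE(\bar g)=O(z^{-q})\,.
\]
It satisfies the same closeness hypotheses as $g$.

\textbf{Step 2} (integration from the core). The core is the fixed set of the circle generated by $\sigma$, so it is totally geodesic for $\bar g$. Take a geodesic that leaves it orthogonally, with arc length $r$. This geodesic is orthogonal to all the orbits. Moving it by $\TT_i$ gives \emph{normal coordinates}, in which $\bar g=\dd r^2+\dd x^TG(r)\dd x$. We normalize $x$ to agree with the original coordinate on $z=Z$.

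Since $\bar g$ is close to $B_0$, we have $-\dd\log z/\dd r\in[\frac12,2]$. With $\hat r=\min(r,1)$, this implies
\begin{equation}\label{eq:int}
\int_0^rz^{-q}\,\dd r\leqslant C\,\hat r\,z(r)^{-q}\,.
\end{equation}

We work in a parallel orthonormal frame along the geodesic. Let $P$ be the projection on the frame vector that is normal, at $r=0$, to both the core and the geodesic. The Killing fields form a matrix $J$ with $G=J^TJ$ and $J'=WJ$, where $W$ is now the shape operator in this frame. Since the core is totally geodesic, $W=P/r+O(r)$. Equation \eqref{eq:ode} keeps its form in this frame, because the Lie and covariant derivatives of $W$ differ by $[W,W]=0$.

For an exact black hole, the shape operator is $W_B=F'F^{-1}$, where
\[
F(r)=\cosh^{2/d}\!\big(\tfrac{dr}2\big)\Big(\tfrac2d\tanh\big(\tfrac{dr}2\big)P+1-P\Big)\,.
\]
The difference $Y=W-W_B$ tends to $0$ as $r\to0$. With $H_B=\tr W_B>0$, it satisfies
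\begin{equation}\label{eq:Y}
(\tr Y)'+(H+H_B)\tr Y=-\tr\EE^{\rm tan}\,,\qquad Y'+HY=-\EE^{\rm tan}-(\tr Y)\,W_B\,.
\end{equation}
We also have $H>0$. Indeed, $H$ starts at $+\infty$, and $H'=d^2-\tr\EE^{\rm tan}-H^2$ would be positive at a first zero.

The first equation in \eqref{eq:Y} and \eqref{eq:int} now give $|\tr Y|\leqslant C\hat rz^{-q}$. Since $|W_B|\leqslant C/\hat r$, the second equation gives $|Y|\leqslant C\hat rz^{-q}$.

Next, $(F^{-1}J)'=(F^{-1}YF)(F^{-1}J)$, and $|F||F^{-1}|\leqslant C/\hat r$. Using \eqref{eq:int} again,
\[
J=F(1+e)J_0\,,\qquad|e|\leqslant C\hat rz^{-q}\,,\qquad J_0\equiv PJ'(0)+(1-P)J(0)\,.
\]
The circle generated by $\sigma$ rotates the normal plane of the core once, so $J_0\sigma=PJ_0\sigma$ has length $2\pi$. Hence $Q\equiv J_0^T\big(\frac4{d^2}P+1-P\big)J_0$ is normalized, and $J_0^TF^2J_0=G_Q$. Since $|FeF^{-1}|\leqslant Cz^{-q}$, we obtain
\begin{equation}\label{eq:birk}
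(1-Cz^{-q})\,G_Q(r)\leqslant G(r)\leqslant(1+Cz^{-q})\,G_Q(r)\,.
\end{equation}
The matrix $Q$ does not depend on $q$. Let $B=B(U,\sigma)$ be the corresponding black hole, placed on the tube by setting $\rho=r$ in normal coordinates.

All derivatives of $\bar g-B$ are bounded. Near the core this holds because the normal coordinates are Fermi coordinates for both metrics, whose curvatures are bounded with all derivatives. For $r\geqslant1$ it follows from \eqref{eq:birk}, the bound on $W$, and differentiation of \eqref{eq:ode}. Since $q$ is arbitrary, interpolation on balls of the universal cover upgrades \eqref{eq:birk} to $\bar g-B=O(z^{-\infty})$. By Step 1, also $g-B=O(z^{-\infty})$.

\textbf{Step 3} (matching at the boundary). Let $Q_0$ correspond to $U_0$. Let $\rho_Z$ and $r_Z$ be the distances from the core to $\{z=Z\}$ for $B_0$ and $\bar g$ respectively. Both are large. On this slice, the hypothesis and \eqref{eq:birk} give
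\[
G_Q(r_Z)=(1+O(\eta))\,G_{Q_0}(\rho_Z)\,.
\]
By (B2), $r_Z-\rho_Z=O(\eta)$ and $Q=(1+O(\eta))Q_0$. Therefore $U-U_0=O(\eta)$, and the two values of $\log z_*$ differ by $O(\eta)$.

For $Z\leqslant z\leqslant8Z$ we have $\bar g-B_0=O(\eta)$. This region has bounded width, so the normal geodesic flows of the two metrics from $z=Z$ differ by $O(\eta)$ there. On $2Z\leqslant z\leqslant4Z$, the map defined by the normal coordinates is thus within $O(\eta)$ of the identity in $(z,x)$, with all derivatives measured in the metric.

We define $\psi$ to be the identity for $z\leqslant2Z$ and the normal coordinate map for $z\geqslant4Z$, and we interpolate with a cutoff in between. This is a diffeomorphism. We have $\psi^*g-B=O(\eta)$ for $z\leqslant4Z$, and $\psi^*g-B=O(z^{-\infty})$ for $z\geqslant4Z$. The latter is also $O(\eta)$, because $Z^{-q_0}\leqslant\eta$.
\end{proof}

\end{document}
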